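# Global well-posedness of the periodic Zakharov–Kuznetsov equation in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Zakharov–Kuznetsov equation is globally well-posed in $H^s$, $s\ge1$, on every flat two-dimensional torus, with uniqueness in $L^\infty_tH^1$. In particular, smooth periodic solutions of any size remain smooth for all time. The best previous result was local well-posedness for $s>1$ on rational tori. The same argument gives unconditional global well-posedness of the doubly periodic KP-I equation in its energy space.

## 1. Introduction

Let $\mathbb T$ be the quotient of $\mathbb R^2$ by an arbitrary lattice. We study real solutions of
$$\partial_tu+\partial_x\Delta u+u\,\partial_xu=0,\qquad (x,y)\in\mathbb T. \tag{ZK}$$
The mass $\int u^2$ and the energy $\int(\frac12|\nabla u|^2-\frac16u^3)$ are formally conserved, and together they control the $H^1$ norm.

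### Previous results

Global well-posedness in $H^1$ is due to Faminskii [3] on the plane and to Molinet and Pilod [13] on the cylinder. Both results have since been extended below $H^1$; see for example [7, 14].

On the square torus, Linares, Panthee, Robert and Tzvetkov [11] showed that Picard iteration fails, and proved local well-posedness for $s>5/3$. Schippa [16] reached $s>3/2$. The best known result is local well-posedness for $s>1$, by Kinoshita and Schippa [9]. They note that $s=1$ is the limit of their method, and that their proof extends to rational tori but not to the torus of aspect ratio $\sqrt3$.

The existence time in these theorems depends on a norm that the conservation laws do not control. To my knowledge, both uniqueness of finite-energy solutions and global existence of smooth solutions were open.

### Results

**Theorem 1.** Let $\mathbb T$ be any flat two-torus, let $s\ge1$, and let $u_0\in H^s(\mathbb T)$ be real.

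1. (ZK) has a solution $u\in C(\mathbb R;H^s)$ with $u(0)=u_0$. It conserves mass and energy. For every $T>0$, the map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$.
2. On any interval containing $0$, it is the only real distributional solution in $L^\infty_tH^1$ with this datum.
3. If $\|u_0\|_{H^1},\|v_0\|_{H^1}\le R$, the corresponding solutions satisfy, with $C=C(\mathbb T,s,R)$,
$$\|u(t)\|_{H^s}\le Ce^{C|t|}\|u_0\|_{H^s},\qquad \|u(t)-v(t)\|_{H^{-1/2}}\le Ce^{C|t|}\|u_0-v_0\|_{H^{-1/2}}.$$

In particular, smooth data give global smooth solutions.

The proof also applies to
$$\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+u\,\partial_xu=0 \tag{KP-I}$$
on a rectangular torus. Its energy space $E$ consists of the real functions with zero $x$-mean and $\partial_xu,\ \partial_x^{-1}\partial_yu\in L^2$.

For this equation Ionescu and Kenig [5] proved global well-posedness in the smaller "second energy space". Zhang [18] proved local well-posedness in a Besov space strictly contained in $E$. His preprint arXiv:1202.5801 announced the energy space, but the published theorem is the Besov one. Robert [15] lists the removal of the remaining logarithmic divergence as an open problem.

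**Theorem 2.** On any torus $(\mathbb R/L_1\mathbb Z)\times(\mathbb R/L_2\mathbb Z)$, each $u_0\in E$ gives a solution $u\in C(\mathbb R;E)$ of (KP-I). It conserves mass and energy, and it is unique in $L^\infty_tE$ on any interval containing $0$. The map $u_0\mapsto u$ is continuous from $E$ to $C([-T,T];E)$. For data in a bounded subset of $E$,
$$\|u(t)-v(t)\|_{L^2}\le Ce^{C|t|}\|u_0-v_0\|_{L^2}.$$

### Method

We follow the idea of Robert's treatment of KP-I on the cylinder [15], which builds on [6, 10, 18]. Waves of frequency $N$ are followed for a time $1/N$. The energy estimate then reduces to a trilinear estimate on the near-resonant set. Since frequencies are discrete, that estimate is proved by measuring sections of the set, and not by changing variables.

Three further ingredients allow us to reach the endpoint on a torus.

* We count sections through the double Cauchy–Schwarz argument of Loomis and Whitney [12], which is also used in [9, §4]. We apply it to all low frequencies at once, so no logarithm appears. For (ZK) it leads to counting lattice points near two conics. At the time scale $1/N$ a simple tangency of these conics is harmless.
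* The count degenerates in three directions. We use equivalent Sobolev norms whose resonant flux vanishes in those directions. This removes all arithmetic conditions on the torus.
* We implement the time scale $1/N$ by a cubic correction of the norm, in the spirit of [2]. No auxiliary function space is needed, so uniqueness is unconditional.

## 2. Notation

Let $\Lambda$ be the frequency lattice, with points $k=(\xi,\eta)$. We give $\mathbb T$ total measure one. Implicit constants may depend on $\Lambda$ and $s$.

For (ZK) the mean $c$ of a solution is conserved, and $u(t,x+ct,y)-c$ is a solution with mean zero. Translation by $h$ changes $f$ by $O(|h|\,\|f\|_{H^{1/2}})$ in $H^{-1/2}$. It therefore suffices to prove Theorem 1 for solutions with mean zero.

We treat the two equations together, with the following notation.

| | $\Lambda'$ | $\rho(k)^2$ | $\lvert k\rvert_*$ |
|---|---|---|---|
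| (ZK) | $\Lambda\setminus\{0\}$ | $\xi^2+\eta^2$ | $\lvert k\rvert$ |
| (KP-I) | $\Lambda\setminus\{\xi=0\}$ | $\xi^2+\eta^2/\xi^2$ | $\lvert\xi\rvert$ |

On $\Lambda'$ we have $|\xi|\le|k|_*\le\rho$ and $|k|_*\gtrsim1$. Put $\omega=\xi\rho^2$. Both equations read
$$\partial_t\hat u(k)=i\omega(k)\hat u(k)-\tfrac{i\xi}2\,\widehat{u^2}(k),\qquad k\in\Lambda'. \tag{1}$$
Let $E$ be the space of real functions with spectrum in $\Lambda'$ and $\|u\|_E=\|\rho\hat u\|_{\ell^2}<\infty$. The energy is $\mathcal E(u)=\frac12\|u\|_E^2-\frac16\int u^3$.

A *solution* on an interval $J$ is a function $u\in L^\infty(J;E)$ satisfying (1) in distributions. Its Fourier coefficients are Lipschitz in time, so we take $u$ weakly continuous. A *truncated solution* has spectrum in the finite set $\{\rho\le n\}$ and satisfies (1) on that set.

For dyadic $H\ge2$, let $u_H=P_Hu$ be the Fourier restriction of $u$ to $H\le\rho<2H$. Let $P_1$ be the restriction to $\rho<2$. Since $\#\{\rho<2H\}\lesssim H^3$,
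$$\|u_H\|_{L^p}\lesssim H^{3(1/2-1/p)}\|u_H\|_{L^2},\qquad 2\le p\le\infty .$$
Summing in $H$ gives
$$\|u\|_{L^4}\lesssim\|u\|_E,\qquad \|u\|_{L^3}\lesssim\|u\|_{L^2}^{1/2}\|u\|_E^{1/2}. \tag{2}$$
Hence mass and energy control $\|u\|_E$. Moreover, $E$ embeds compactly in $L^2$ and in $L^3$.

## 3. Trilinear forms

Let $\Gamma$ be the set of triples $(k_1,k_2,k_3)\in(\Lambda')^3$ with sum zero. On $\Gamma$ put
$$N=\max_j|k_j|_*,\qquad \Omega=\omega(k_1)+\omega(k_2)+\omega(k_3).$$
For a kernel $K\ge0$ on $\Gamma$, let $\|K\|$ be the best constant in
$$\sum_\Gamma K\,f_1(k_1)f_2(k_2)f_3(k_3)\le\|K\|\prod_j\|f_j\|_{\ell^2},\qquad f_j\ge0 .$$
For $G\subset\Gamma$ write $\|G\|=\|\mathbf 1_G\|$. This norm is monotone and invariant under relabelling of the three frequencies. Define
$$Z_G(p,q)=\{k:\ (p,k,-p-k)\in G\ \text{ and }\ (-q-k,k,q)\in G\}.$$

**Lemma 3.**

(i) For each $j$, $\|G\|^2\le\sup_q\#\{(k_1,k_2,k_3)\in G:k_j=q\}$.

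(ii) $\|G\|^2\le\sup_{p,q}\#Z_G(p,q)$.

(iii) Let $[\,\cdot\,]$ be a seminorm on $\mathbb R^2$, and suppose $K=0$ where $\max_j[k_j]=0$. Then
$$\|K\|\lesssim\sup_{D\in2^{\mathbb Z}}\|K\mathbf 1_{D\le\max_j[k_j]<2D}\|.$$

*Proof.* For (i), take $j=3$ and bound the sum by $(\sum_Gf_1^2f_2^2)^{1/2}(\sum_Gf_3^2)^{1/2}$.

For (ii), apply Cauchy–Schwarz with $k_2=k$ fixed, and then in $k$:
$$\sum_Gf_1f_2f_3\le\|f_2\|_{\ell^2}\Big(\sum_k\ \sum_{p:(p,k,-p-k)\in G}f_1(p)^2\sum_{q:(-q-k,k,q)\in G}f_3(q)^2\Big)^{1/2}.$$
The expression in parentheses equals $\sum_{p,q}f_1(p)^2f_3(q)^2\,\#Z_G(p,q)$.

For (iii), on the piece indexed by $D$ at least two frequencies satisfy $D/2\le[k_j]<2D$. Restrict the two corresponding functions to that region and apply Cauchy–Schwarz in $D$. ∎

## 4. The resonance estimate for (ZK)

Following [4], put $a=\xi+\eta/\sqrt3$ and $b=\xi-\eta/\sqrt3$. Then
$$\omega=\tfrac12(a^3+b^3),\qquad\Omega=\tfrac32(a_1a_2a_3+b_1b_2b_3). \tag{3}$$
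The degenerate directions are the lines $a=0$, $b=0$ and $\xi=0$. For a triple, define
$$\kappa=\frac1N\min_{\ell\in\{a,b,\xi\}}\max_j|\ell(k_j)|\in[0,1],\qquad \theta=\kappa^{1/2}+\frac{|\Omega|}{N^2}.$$

**Proposition 4.** For (ZK), $\Big\|\dfrac{\theta N}{N+|\Omega|}\Big\|<\infty$.

The main step is the following count.

**Lemma 5.** For $D>0$, $0<\delta\le1$ and $\lambda\ge1$, the set
$$G=\{D\le N<2D,\ \ \delta\le\kappa<2\delta,\ \ |\Omega|\le\lambda D\}$$
satisfies $\|G\|^2\lesssim\lambda/\delta$.

*Proof of Proposition 4.* By Lemma 3(iii) we may restrict to $D\le N<2D$. The term $|\Omega|/N^2$ in $\theta$ contributes a kernel of size at most $1/D$. It is bounded by Lemma 3(i), since there are $O(D^2)$ frequencies.

For the term $\kappa^{1/2}$, split according to the form $\ell$ that attains the minimum, and apply Lemma 3(iii) with the seminorm $|\ell|$. Each resulting piece meets $O(1)$ dyadic ranges of $\kappa$. Lemma 5 therefore gives $\|\kappa^{1/2}\mathbf 1_{|\Omega|\le\lambda D}\|\lesssim\lambda^{1/2}$ on our range of $N$. Finally,
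$$\frac N{N+|\Omega|}\lesssim\sum_{\lambda=1,2,4,\dots}\lambda^{-1}\mathbf 1_{|\Omega|\le\lambda D}, \tag{4}$$
and $\sum\lambda^{-1/2}<\infty$. ∎

*Proof of Lemma 5.* We may assume $D\gtrsim1$, since otherwise $G$ is empty. For $p$ with $(a,b)$-coordinates $(p_a,p_b)$, define the quadratic polynomial
$$\Phi_p(k)=\omega(k+p)-\omega(k)-\omega(p)=\tfrac32\big[p_a\,a(a+p_a)+p_b\,b(b+p_b)\big].$$
For any real triple with sum zero, put $v_j=\nabla\omega(k_j)$. Then
$$\Phi_{k_1}(k_2)=\Phi_{k_3}(k_2)=-\Omega,\qquad\nabla\Phi_{k_1}(k_2)=v_3-v_2,\qquad\nabla\Phi_{k_3}(k_2)=v_1-v_2 .$$
In $(a,b)$-coordinates $v_j=\frac32(a_j^2,b_j^2)$. Expanding gives the factorization used in [7]:
$$\det(v_1-v_2,\,v_3-v_2)=\tfrac94(a_1b_2-a_2b_1)(a_1b_1+a_2b_2+a_3b_3). \tag{5}$$

**Step 1. A crude bound.** Three real numbers with equal squares and sum zero all vanish. Thus $v_1=v_2=v_3$ only for the zero triple, and by homogeneity $\max_{i,j}|v_i-v_j|\gtrsim D^2$ on $G$. After splitting $G$ and relabelling, assume $|v_1-v_2|\gtrsim D^2$.

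Fix $k_3=q$. Discs of a small fixed radius about the possible points $k_2$ are disjoint, and they lie in
$$\{|k|\lesssim D,\ \ |\Phi_q|\lesssim\lambda D+D^2,\ \ |\nabla\Phi_q|\gtrsim D^2\}.$$
Split this set according to the larger partial derivative. Since $\Phi_q$ has at most two monotone pieces on each line, Fubini's theorem shows that the area is $O(\lambda+D)$. By Lemma 3(i), $\|G\|^2\lesssim\lambda+D$.

We will choose small constants $\delta_0$, then $\varepsilon_1$, then $\varepsilon$. The crude bound proves the lemma if $\lambda>\varepsilon\delta D$. So we return to the original set $G$ and assume
$$\lambda\le\varepsilon\delta D. \tag{6}$$

**Step 2. A counting criterion.** Let $G'\subset G$, and let $(\alpha,\beta)$ be one of the coordinate systems $(a,b)$, $(b,a)$, $(\xi,\eta)$. Every $k\in Z_{G'}(p,q)$ satisfies $|\Phi_p(k)|,|\Phi_q(k)|\le\lambda D$. Suppose that for all $p,q$ and all such $k$,
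$$|\partial_\alpha\Phi_q(k)|\gtrsim D^2. \tag{G1}$$
The Hessian of $\Phi_q$ is $O(D)$. Hence, changing only $\alpha$, and by $O(\lambda/D)=O(\varepsilon\delta)$, we reach a point $k^*$ with
$$\Phi_q(k^*)=0,\qquad|\partial_\alpha\Phi_q(k^*)|\gtrsim D^2,\qquad|\Phi_p(k^*)|\lesssim\lambda D .$$
Near $k^*$ the conic $\Phi_q=0$ is a graph $\alpha=\psi(\beta)$. Differentiation along it is given by
$$V=\partial_\beta-\frac{\partial_\beta\Phi_q}{\partial_\alpha\Phi_q}\,\partial_\alpha .$$
Suppose also that, for all these points,
$$|V\Phi_p(k^*)|+|V^2\Phi_p(k^*)|\gtrsim\delta D. \tag{G2}$$
We claim that then $\|G'\|^2\lesssim\lambda/\delta$.

Fix $p,q$. Each $k^*$ belongs, for $r=1$ or $r=2$, to
$$\{|k|\lesssim D,\ \ \Phi_q=0,\ \ |\partial_\alpha\Phi_q|\gtrsim D^2,\ \ |V^r\Phi_p|\gtrsim\delta D\}.$$
This set is defined by boundedly many polynomial conditions of bounded degree, so it has $O(1)$ components. Each is a point or a graph $\alpha=\psi(\beta)$ over an interval, with $|\psi'|\lesssim1$.

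On such a graph, $h(\beta)=\Phi_p(\psi(\beta),\beta)$ satisfies $|h^{(r)}|\gtrsim\delta D$. Thus $\{|h|\lesssim\lambda D\}$ consists of at most two intervals, of length $O((\lambda/\delta)^{1/r})$. The lattice points of $Z_{G'}(p,q)$ lie within distance $O(1)$ of the corresponding arcs. There are therefore $O(\lambda/\delta)$ of them, and Lemma 3(ii) proves the claim.

It remains to split $G$ into $O(1)$ pieces $G'$ that satisfy (G1) and (G2) after relabelling.

**Step 3. Verification.**

*Case A: $\delta\le\delta_0$, and the minimum defining $\kappa$ is attained by $b$.* The case of $a$ is symmetric.

Let $k_1$ be the smallest frequency, and take $(\alpha,\beta)=(a,b)$. Then $|b_j|\lesssim\delta D$ and $|a_2|\sim|a_3|\sim D$. By (3) and (6), $|a_1|\lesssim\delta^2|b_1|+\varepsilon\delta$. Since $|k_1|\gtrsim1$, we obtain
$$|b_1|\gtrsim1,\qquad|a_1|\lesssim\delta|b_1| .$$
For $k\in Z_{G'}(p,q)$ it follows that $|q_a(2a+q_a)|\sim D^2$, which is (G1).

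Differentiating $\Phi_q(\psi(b),b)=0$ once and twice gives $\psi'=O(\delta^2)$ and $\psi''=O(\delta/D)$ at $k^*$. Hence, at $k^*$,
$$\tfrac23V\Phi_p=p_b(2b+p_b)+p_a(2a+p_a)\psi'=p_b\big(2b+p_b+O(\delta^3D)\big),$$
$$\tfrac23V^2\Phi_p=2p_b+p_a\big(2\psi'^2+(2a+p_a)\psi''\big)=p_b\big(2+O(\delta^2)\big).$$
Since $\kappa\ge\delta$, we have $\max(|b|,|p_b|)\ge\delta D/2$. If $|p_b|\ge|b|$, the second formula gives (G2). Otherwise $|2b+p_b|\ge|b|$, and the first formula gives (G2) because $|p_b|\gtrsim1$.

*Case B: $\delta\le\delta_0$, and the minimum is attained by $\xi$.*

Take $(\alpha,\beta)=(\xi,\eta)$, and label so that $|\eta_1|\le|\eta_3|\le|\eta_2|$. Then
$$\max_j|\xi_j|\sim\delta D,\qquad|\eta_2|\sim|\eta_3|\sim D,\qquad|\eta_1|\le\tfrac12|\eta_2|. \tag{7}$$
Split into $O(1)$ further pieces, on each of which $k_3$ lies in one rectangle of size $\varepsilon_1\delta D\times\varepsilon_1D$. For any real triple satisfying (7),
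$$\partial_\xi\Phi_{k_3}(k_2)=\eta_1^2-\eta_2^2+3(\xi_1^2-\xi_2^2),\qquad\partial_\eta\Phi_{k_3}(k_2)=2(\xi_1\eta_1-\xi_2\eta_2). \tag{8}$$
The first quantity has size $\sim D^2$, so (G1) holds.

Let $k\in Z_{G'}(p,q)$, and consider the real triple $(k_1,k_2,k_3)=(p,k^*,-p-k^*)$. It satisfies (7) and $|\Omega|\lesssim\lambda D$. Put $W=\xi_1\eta_2-\xi_2\eta_1$ and
$$S=\sum_j\xi_j\eta_j^2=\Omega-3\xi_1\xi_2\xi_3=O(\lambda D+\delta^2D^2|p|).$$
Since $\sum_j\eta_j^3=3\eta_1\eta_2\eta_3$, for each $i$ we have
$$\eta_iS-3\xi_i\eta_1\eta_2\eta_3=\sum_j\eta_j^2(\eta_i\xi_j-\xi_i\eta_j)=O(D^2|W|).$$
Choosing $i$ with $|\xi_i|\sim\delta D$ gives $\delta D|\eta_1|\lesssim\lambda+\delta^2D|p|+|W|$. The definition of $W$ gives $D|\xi_1|\lesssim|W|+\delta D|p|$. Together these yield
$$\delta D|p|\lesssim\lambda+\delta^2D|p|+|W|.$$
The first two terms on the right can be absorbed, by (6), $|p|\gtrsim1$ and $\delta\le\delta_0$. Thus $|W|\gtrsim\delta D|p|$.

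Also $|\sum a_jb_j|=|\sum(\xi_j^2-\eta_j^2/3)|\sim D^2$. By (5), at $k^*$,
$$\Big|\partial_\eta\Phi_p-\frac{\partial_\eta\Phi_{k_3}}{\partial_\xi\Phi_{k_3}}\,\partial_\xi\Phi_p\Big|\sim|W|\gtrsim\delta D|p| .$$
Now $q-k_3=(O(\varepsilon_1\delta D),O(\varepsilon_1D))$. By (8), replacing $k_3$ by $q$ changes the quotient by $O(\varepsilon_1\delta)$. Since $|\partial_\xi\Phi_p|\lesssim D|p|$, we get $|V\Phi_p(k^*)|\gtrsim\delta D|p|$ for small $\varepsilon_1$. This proves (G2).

*Case C: $\delta>\delta_0$, and the smallest frequency $k_1$ satisfies $|k_1|\le\varepsilon_1D$.*

Constants may now depend on $\delta_0$. Take $(\alpha,\beta)=(a,b)$. For small $\varepsilon_1$ we have $|a|,|b|,|a+b|\sim D$, both at $k\in Z_{G'}(p,q)$ and at nearby points such as $k^*$. Since $|k+q|\le\varepsilon_1D$,
$$\nabla\Phi_q=-\tfrac32(a^2,b^2)+O(\varepsilon_1D^2).$$
Thus (G1) holds, and $\psi'=-b^2/a^2+O(\varepsilon_1)$.

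From $|\Phi_p(k^*)|\lesssim\lambda D\lesssim\varepsilon|p|D^2$ we obtain $p_a=-p_bb^2/a^2+O(\varepsilon_1|p|)$. In particular $|p_b|\sim|p|$. Therefore
$$\tfrac23V\Phi_p(k^*)=2p_b\,b\,\frac{a^3+b^3}{a^3}+O(\varepsilon_1|p|D).$$
This has size $\gtrsim|p|D\gtrsim D$, which proves (G2).

*Case D: $\delta>\delta_0$, and all $|k_j|>\varepsilon_1D$.*

Let $\mathcal K$ be the compact set of real triples with sum zero, $1\le N\le2$, $\min|k_j|\ge\varepsilon_1$ and $\kappa\ge\delta_0$. We claim that each triple in $\mathcal K$ with $\Omega=0$ admits a labelling and a choice $\alpha\in\{a,b\}$ such that
$$\partial_\alpha\Phi_q(k)\ne0,\qquad(V\Phi_p(k),V^2\Phi_p(k))\ne(0,0)\qquad\text{at }(p,k,q)=(k_1,k_2,k_3). \tag{9}$$

First, the $k_j$ span $\mathbb R^2$. Indeed, if $k_j=\tau_jk_0$, then $0=\Omega=3\tau_1\tau_2\tau_3\,\omega(k_0)$. This forces all $\xi_j=0$, contrary to $\kappa\ge\delta_0$.

If $v_1,v_2,v_3$ are not collinear, then $\nabla\Phi_p$ and $\nabla\Phi_q$ are independent at $k$, and (9) holds.

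Otherwise, working in $(a,b)$-coordinates, write $v_j=v_0+t_je$ with $e\neq0$. Set
$$(d_1,d_2,d_3)=(t_2-t_3,\ t_3-t_1,\ t_1-t_2),\qquad Q_j=\nabla^2\omega(k_j)[e^\perp,e^\perp].$$
By Step 1, $d\ne0$. Since $\nabla^2\omega=3\operatorname{diag}(a,b)$, the number $Q_j$ is the value at $k_j$ of a nonzero linear form. Hence $Q\neq0$, and $\sum Q_j=\sum d_j=0$.

There exist $i\ne j$ with $Q_id_j+Q_jd_i\ne0$. If not, summing over $j\ne i$ would also give $Q_id_i=0$ for each $i$. The product of the two nonzero linear forms $z\mapsto Q\cdot z$ and $z\mapsto d\cdot z$ would then vanish identically, which is impossible.

We may thus relabel so that $Q_1d_3+Q_3d_1\ne0$ and $d_3\ne0$. Then $\nabla\Phi_q(k)=d_3e\ne0$ and $\nabla\Phi_p(k)=-d_1e$. Let $\gamma$ be a curve in $\{\Phi_q=0\}$ with $\gamma(0)=k$ and $\gamma'(0)=e^\perp$. The Hessian of $\Phi_{k_j}$ is $\nabla^2\omega(k_j)$, so $d_3\,e\cdot\gamma''(0)=-Q_3$. Consequently
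$$(\Phi_p\circ\gamma)'(0)=0,\qquad(\Phi_p\circ\gamma)''(0)=\frac{Q_1d_3+Q_3d_1}{d_3}\ne0 .$$
This proves (9).

By continuity, there are open discs $U_j$ centred at $k_j$ such that (9) holds with uniform lower bounds on $U_1\times2U_2\times U_3$. Here $2U_2$ is the concentric disc of twice the radius. Finitely many of the products $U_1\times U_2\times U_3$, each with its own labelling, cover $\mathcal K\cap\{\Omega=0\}$. For small $\varepsilon$ they also cover $\mathcal K\cap\{|\Omega|\lesssim\varepsilon\}$.

By (6), the last set contains all the triples of Case D divided by $D$. Split these triples according to the cover. We have $|k^*-k|/D\lesssim\varepsilon$, and $\partial_\alpha\Phi_q$, $V\Phi_p$, $V^2\Phi_p$ are homogeneous in $(p,k,q)$ of degrees $2,2,1$. So (G1) and (G2) hold on each piece. ∎

## 5. The resonance estimate for (KP-I)

**Proposition 6.** For (KP-I), $\Big\|\dfrac N{N+|\Omega|}\Big\|<\infty$.

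*Proof.* By Lemma 3(iii) and (4), it suffices to prove $\|G\|^2\lesssim\lambda^{3/2}$ for $G=\{D\le N<2D,\ |\Omega|\le\lambda D\}$. We may assume that $|\xi_1|$ is smallest, so that $|\xi_2|\sim|\xi_3|\sim D$.

Put $P=\xi_1\xi_2\xi_3$ and $W=\xi_1\eta_2-\xi_2\eta_1=\xi_2\eta_3-\xi_3\eta_2$. Then $\Omega=(3P^2-W^2)/P$. One of the numbers $|W\pm\sqrt3P|$ is at least $|P|$. Hence $|W-\gamma P|\le|\Omega|$ for some $\gamma\in\{\pm\sqrt3\}$, and we split $G$ according to $\gamma$.

Write $r_j=\eta_j/\xi_j$. Dividing by $\xi_1\xi_2$ and by $\xi_2\xi_3$ gives two conditions in the coordinates $r\pm\sqrt3\xi$ of [6, 15]:
$$|(r_2+\gamma\xi_2)-(r_1-\gamma\xi_1)|\lesssim\frac\lambda{|\xi_1|},\qquad|(r_3+\gamma\xi_3)-(r_2-\gamma\xi_2)|\lesssim\frac\lambda D. \tag{10}$$

On the part where $|\xi_1|<\lambda^{1/2}$, fix $k_2$. There are $O(\lambda^{1/2})$ choices of $\xi_1$. For each, the first inequality leaves $O(\lambda)$ choices of $\eta_1$. Apply Lemma 3(i).

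On the remaining part $G'$, fix $p,q$ and let $(\xi,\eta)\in Z_{G'}(p,q)$. By (10), $p$ determines $\eta/\xi+\gamma\xi$ up to $O(\lambda^{1/2})$, and $q$ determines $\eta/\xi-\gamma\xi$ up to $O(\lambda/D)$. Here $\lambda/D\lesssim\lambda^{1/2}$. Subtracting leaves $O(\lambda^{1/2})$ choices of $\xi$. For each, the second condition leaves $O(\lambda)$ choices of $\eta$. Apply Lemma 3(ii). ∎

## 6. Finite-energy solutions lie in $L^2_tL^\infty$

This section is a short-time Strichartz argument in the style of [5, 10]. It applies to both equations.

**Proposition 7.** Let $u$ be a solution or a truncated solution on an interval $J$ with $|J|\le1$, and suppose $\sup_J\|u\|_E\le R$. Then $\|u\|_{L^2(J;L^\infty)}\le C(R)$.

*Proof.* We first show that, for every interval $I$ with $|I|\le1/H$,
$$\|e^{it\omega}P_Hf\|_{L^2(I;L^\infty)}\lesssim H^{5/12}\|f\|_{L^2}. \tag{11}$$
For summable $\varphi\ge0$, put $B_\varphi(t)=\sup_{x,y}|\sum_k\varphi(k)e^{i(x\xi+y\eta+t\omega(k))}|$. If $\varphi\gtrsim1$ on the spectrum of $f$, the $TT^*$ argument and Young's inequality give
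$$\|e^{it\omega}f\|^2_{L^2(I;L^\infty)}\lesssim\|f\|_{L^2}^2\int_{|t|\le1/H}B_\varphi(t)\,dt .$$

We use van der Corput's third derivative test [17, Theorem 5.11] in the following form. If $\phi$ is a real cubic polynomial with leading coefficient of size $\sim|t|$, then any sum of $e^{i\phi(n)}$ over $O(H)$ consecutive integers is $O(w(t))$, where
$$w(t)=H|t|^{1/6}+H^{1/2}|t|^{-1/6}.$$

For (ZK), choose a basis $e_1,e_2$ of $\Lambda$ with $\omega(e_1)\ne0$. Let $\varphi$ be the indicator of $\{n_1e_1+n_2e_2:|n_i|\le CH\}$. Summing first in $n_1$ gives $B_\varphi\lesssim Hw$. The integral is $O(H^{5/6})$, which proves (11).

For (KP-I), split the spectrum into pieces $\nu\le\pm\xi<2\nu$, with $\nu$ dyadic and $1\lesssim\nu\lesssim H$. By symmetry take the positive sign. Put $\sigma=(H^2\nu)^{-1}$ and $\varphi=\mathbf 1_{\nu\le\xi<2\nu}\,e^{-\sigma\eta^2/\xi}$. Then $\varphi\ge e^{-8}$ on the piece. With $\zeta=\sigma-it$, Poisson summation gives
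$$\sum_\eta e^{iy\eta-\zeta\eta^2/\xi}=c\,(\xi/\zeta)^{1/2}\sum_{y'\in y+L_2\mathbb Z}e^{-\xi y'^2/(4\zeta)} .$$
For $|t|\le1/H$ we have $\nu\operatorname{Re}(1/\zeta)\gtrsim1$. The exponent on the right is linear in $\xi$, so its imaginary part only shifts $x$. The amplitude $\xi^{1/2}e^{-\xi y'^2\operatorname{Re}(1/\zeta)/4}$ has supremum and total variation $O(\nu^{1/2}e^{-c'y'^2})$ on $[\nu,2\nu]$, for some $c'>0$.

Summation by parts in $\xi$ now gives $B_\varphi(t)\lesssim(\nu/|t|)^{1/2}w(t)$. The integral is $O(\nu^{1/2}H^{1/3})$. Taking square roots and summing in $\nu$ proves (11).

Now put $A_H=\|u_H\|_{L^2(J;L^\infty)}$. Divide $J$ into $H$ equal intervals, and apply Duhamel's formula and (11) on each. This gives
$$A_H^2\lesssim H^{5/6}\big(H\cdot H^{-2}R^2+H^{-1}\|P_H\partial_x(u^2)\|^2_{L^2(J;L^2)}\big).$$
Write $u^2=\sum_Lu_L(u_{\le L}+u_{<L})$, with $L$ dyadic. The term indexed by $L$ has $|\xi|\lesssim L$ on its spectrum, and $\|u_L\|_{L^2}\lesssim R/L$. Therefore
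$$A_H\lesssim RH^{-1/12}\Big(1+\sum_L\min(1,H/L)\sum_{L'\le L}A_{L'}\Big).$$
So a bound $A_H\lesssim_RH^\gamma$ with $0<\gamma<1$ improves to $A_H\lesssim_RH^{\gamma-1/12}$.

Section 2 gives $A_H\lesssim RH^{1/2}$, so we may start with $\gamma=13/24$. Seven iterations give $A_H\lesssim_RH^{-1/24}$, which is summable over dyadic $H$. ∎

## 7. Energy estimates

### Adapted norms for (ZK)

For $s\in\mathbb R$, choose a smooth, positive, even function $\mu_s$ on $\mathbb R^2\setminus\{0\}$, homogeneous of degree $2s$, such that
$$\mu_s=\frac{|a|^{2s+1}}{|\xi|}\quad\text{if }|b|\le\frac{|a|}4,\qquad\mu_s=\frac{|b|^{2s+1}}{|\xi|}\quad\text{if }|a|\le\frac{|b|}4 .$$
An angular partition of unity gives such a function. Since $\mu_s\sim|k|^{2s}$, it defines an equivalent $H^s$ norm on functions with mean zero.

Put $g_s=\xi\mu_s$. In the first cone $g_s=\operatorname{sgn}(a)|a|^{2s+1}$ depends only on $a$. In the second it depends only on $b$.

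**Lemma 8.** Label a triple in $\Gamma$ so that $M=|k_1|$ is the smallest length. Then
$$|g_s(k_2)+g_s(k_3)|\lesssim\theta MN^{2s},\qquad\frac{|\xi_j|}{|k_j|}\lesssim\theta\Big(\frac NM\Big)^{1/2}\quad(j=1,2,3). \tag{12}$$

*Proof.* We have $|k_2|,|k_3|\ge N/2$, and
$$|g_s(k_2)+g_s(k_3)|\lesssim MN^{2s},\qquad|\mu_s(k_2)-\mu_s(k_3)|\lesssim MN^{2s-1}.$$
These follow from the mean value theorem if $M\le N/4$, and are trivial otherwise. Thus (12) holds when $\theta\gtrsim1$, and we may assume that $\theta$ is small.

Suppose the minimum defining $\kappa$ is attained by $b$; the case of $a$ is symmetric. Then $k_2$ and $k_3$ lie in the first cone. By (3) and $M\gtrsim1$,
$$|a_1|\lesssim\kappa^2|b_1|+|\Omega|/N^2\lesssim\theta M .$$
Since $|g_s(k_2)+g_s(k_3)|\lesssim|a_1|N^{2s}$, the first bound follows. As $\theta$ is small, we also have $M\sim|b_1|\le\kappa N$. Hence $\theta(N/M)^{1/2}\gtrsim1$, which gives the second bound.

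Suppose the minimum is attained by $\xi$, so that all $|\xi_j|\le\kappa N$. We have
$$\Omega=\xi_1(|k_1|^2-|k_3|^2)+\xi_2(|k_2|^2-|k_3|^2).$$
If $M\le N/4$, this gives $|\xi_1|\lesssim\kappa M+|\Omega|/N^2$. If $M>N/4$, the same bound is trivial. So $|\xi_j|\lesssim\theta|k_j|$ for all $j$, which gives the second bound. The first follows from
$$g_s(k_2)+g_s(k_3)=\xi_2\big(\mu_s(k_2)-\mu_s(k_3)\big)-\xi_1\mu_s(k_3).\qquad∎$$

### Differences of solutions

Let $\mu=\mu_{-1/2}$ for (ZK) and $\mu=1$ for (KP-I). Put $g=\xi\mu$ and
$$\|f\|_X^2=\sum_{\Lambda'}\mu|\hat f|^2,\qquad\|f\|_Y^2=\sum_{\Lambda'}|k|_*^2|\hat f|^2,\qquad m=g(k_2)+g(k_3).$$
Here the triple is not ordered.

For (KP-I), $m=-\xi_1$. For (ZK), Lemma 8 gives
$$|m|\lesssim\theta\,|k_1|\,|k_2|^{-1/2}|k_3|^{-1/2}.$$
To see this, use the first bound in (12) when $k_1$ is smallest. Otherwise use the second, together with $|g(k_j)|\lesssim|\xi_j|/|k_j|$.

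Propositions 4 and 6 therefore give, for both equations,
$$\sum_\Gamma\frac{N|m|}{N+|\Omega|}\,|\hat f_1(k_1)\hat f_2(k_2)\hat f_3(k_3)|\lesssim\|f_1\|_Y\|f_2\|_X\|f_3\|_X. \tag{13}$$

We also need, for $z,w\in E$,
$$\|zw\|_X\lesssim(\|z\|_{L^\infty}+\|z\|_E)\|w\|_X. \tag{14}$$
For (KP-I) this is obvious. For (ZK), by duality it suffices to bound multiplication by $z$ on $H^{1/2}$. Let $\Delta_hf=f(\cdot+h)-f$. Then
$$\|f\|^2_{H^{1/2}}\sim\|f\|_{L^2}^2+\int_{\mathbb R^2}\|\Delta_hf\|_{L^2}^2\frac{dh}{|h|^3},\qquad\|\Delta_h(zf)\|_{L^2}\le\|z\|_{L^\infty}\|\Delta_hf\|_{L^2}+\|\Delta_hz\|_{L^4}\|f\|_{L^4}.$$
The bound follows from $H^{1/2}\subset L^4$ and $\int\|\Delta_hz\|_{H^{1/2}}^2|h|^{-3}dh\lesssim\|z\|_{H^1}^2$.

**Proposition 9.** Let $u,v$ be solutions on an interval $J\ni0$, with $E$-norms at most $R$. Then, with $C=C(R)$,
$$\|u(t)-v(t)\|_X\le Ce^{C|t|}\|u(0)-v(0)\|_X .$$

*Proof.* Put $w=u-v$, $z=(u+v)/2$ and $h=(u^2+v^2)/4$. Then
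$$\partial_t\hat w=i\omega\hat w-i\xi\,\widehat{zw},\qquad\partial_t\hat z=i\omega\hat z-i\xi\hat h .$$
Let $\Pi=\hat z(k_1)\hat w(k_2)\hat w(k_3)$. Symmetrizing in $k_2,k_3$ gives
$$\frac d{dt}\|w\|_X^2=\sum_\Gamma im\,\Pi .$$
This series converges absolutely, with a bound uniform in time. Indeed $|m|\lesssim|\xi_2|+|\xi_3|$, and by (2) the functions with Fourier coefficients $|\hat z|$ and $|\hat w|$ lie in $L^4$.

Next, $\partial_t\Pi=i\Omega\Pi+\mathcal R$, where
$$|\mathcal R|\le N\Big(|\hat h(k_1)\hat w(k_2)\hat w(k_3)|+|\hat z(k_1)\widehat{zw}(k_2)\hat w(k_3)|+|\hat z(k_1)\hat w(k_2)\widehat{zw}(k_3)|\Big).$$
Define
$$F=\|w\|_X^2+\sum_{N>N_0}\frac{im\,\Pi}{N-i\Omega}. \tag{15}$$
Since $(N-i\Omega)^{-1}=\int_0^\infty e^{-N\tau}e^{i\tau\Omega}d\tau$, the correction is the flux accumulated along the free flow over a time $1/N$. It is real, by the symmetry $k_j\mapsto-k_j$. By (13) it is $O(N_0^{-1}R\|w\|_X^2)$. Fix $N_0=N_0(R)$ so large that $\frac12\|w\|_X^2\le F\le2\|w\|_X^2$.

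Differentiating term by term gives
$$F'=\sum_{N\le N_0}im\,\Pi+\sum_{N>N_0}\frac{im\,(N\Pi+\mathcal R)}{N-i\Omega}. \tag{16}$$
Since $\sum_{|k|_*\le N_0}\rho^{-2}<\infty$, we have $\sum_{|k|_*\le N_0}|\hat z|\le C(R)$. By Young's inequality the first sum is at most $C(R)\|w\|_X^2$ in absolute value.

By (13), the second sum is bounded in absolute value by a constant times
$$(\|z\|_Y+\|h\|_Y)\|w\|_X^2+\|z\|_Y\|zw\|_X\|w\|_X .$$
The Leibniz rule gives $\|h\|_Y\lesssim R(\|u\|_{L^\infty}+\|v\|_{L^\infty})$. Together with (14), this yields
$$|F'|\le C(R)\big(1+\|u\|_{L^\infty}+\|v\|_{L^\infty}\big)F .$$

These bounds hold for the sums of the absolute values of the terms, and by Proposition 7 they are locally integrable in time. Each term of (15) is Lipschitz in time. Fubini's theorem therefore shows that $F$ is absolutely continuous and justifies (16). Gronwall's inequality and Proposition 7 finish the proof. ∎

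### Higher regularity for (ZK)

**Proposition 10.** Let $s\ge1$, and let $u$ be a truncated solution of (ZK) with $\sup_t\|u\|_E\le R$. Then $\|u(t)\|_{H^s}\le Ce^{C|t|}\|u(0)\|_{H^s}$, where $C=C(s,R)$ does not depend on the truncation.

*Proof.* Now put $\Pi=\hat u(k_1)\hat u(k_2)\hat u(k_3)$ and $m=\frac13\sum_jg_s(k_j)$. Then
$$\frac d{dt}\sum_{\Lambda'}\mu_s|\hat u|^2=\sum_\Gamma im\,\Pi .$$
If $k_1$ is smallest, the second bound in (12) gives $|g_s(k_1)|\lesssim\theta(N/M)^{1/2}M^{2s+1}\le\theta MN^{2s}$. With the first bound, we obtain
$$|m|\lesssim\theta\,|k_1|\,|k_2|^s|k_3|^s .$$

Define $F$ by (15), with $\sum\mu_s|\hat u|^2$ as its quadratic part. By Proposition 4, $F\sim\|u\|_{H^s}^2$ if $N_0=N_0(s,R)$ is large. Identity (16) holds with $\mathcal R=\partial_t\Pi-i\Omega\Pi$, and truncation only removes terms from $\mathcal R$. Proposition 4 gives
$$|F'|\le C(s,R)\|u\|_{H^s}^2+C\big(\|u^2\|_{H^1}\|u\|_{H^s}^2+\|u\|_{H^1}\|u^2\|_{H^s}\|u\|_{H^s}\big).$$
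By the standard inequality $\|u^2\|_{H^r}\lesssim\|u\|_{L^\infty}\|u\|_{H^r}$ for $r\ge0$, this is at most $C(s,R)(1+\|u\|_{L^\infty})F$. Apply Gronwall's inequality and Proposition 7. ∎

## 8. Proof of Theorems 1 and 2

**Existence.** Let $u_0\in E$. Let $u^n$ be the truncated solution whose datum is the restriction of $u_0$ to $\rho\le n$. It solves a finite system of ordinary differential equations that conserves mass and energy. By (2) it is global, and $\sup_t\|u^n\|_E$ is bounded in terms of $\|u_0\|_E$.

Each Fourier coefficient of $u^n$ is Lipschitz in time, uniformly in $n$. By compactness, a subsequence converges locally uniformly in time, in $L^2$ and in $L^3$, to a solution $u\in L^\infty(\mathbb R;E)$. This solution conserves mass and satisfies $\mathcal E(u(t))\le\mathcal E(u_0)$ for all $t$. For (ZK) with $u_0\in H^s$, it inherits the bound of Proposition 10.

**Uniqueness.** Proposition 9 gives uniqueness in $L^\infty_tE$, and the Lipschitz estimates in both theorems.

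**Conservation and continuity in $E$.** Repeat the construction starting from $u(t_0)$ at time $t_0$. By uniqueness it produces $u$ again, so $\mathcal E(u_0)\le\mathcal E(u(t_0))$. Hence energy is conserved.

Let $u_{0,j}\to u_0$ in $E$, let $u_j$ be the corresponding solutions, and let $t_j\to t$. By Proposition 9 and weak continuity, $u_j(t_j)\to u(t)$ weakly in $E$, and hence strongly in $L^3$. Conservation of energy then gives $\|u_j(t_j)\|_E\to\|u(t)\|_E$, so the convergence is strong in $E$.

This proves both $u\in C(\mathbb R;E)$ and continuity of the flow into $C([-T,T];E)$. Theorem 2 and the case $s=1$ of Theorem 1 follow.

**Continuity in $H^s$ for (ZK), $s>1$.** We use the standard frequency envelope argument; see [1]. Put
$$e_H=\|P_Hu_0\|_{H^s},\qquad c_H=\sum_{H'\le H}\frac{H'}H\,e_{H'} .$$
Let $u^{(H)}$ be the solution with datum $P_{\le H}u_0$, and put $u^{(1/2)}=0$. The estimates already proved give, uniformly on $[-T,T]$,
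$$\|u^{(H)}-u^{(H/2)}\|_{H^{-1/2}}\lesssim H^{-s-1/2}c_H,\qquad\|u^{(H)}-u^{(H/2)}\|_{H^{s+1}}\lesssim Hc_H .$$
The constants here also depend on $T$ and on a bound for $\|u_0\|_{H^1}$. These differences sum to $u$ in $H^{-1/2}$. Therefore
$$\sup_{|t|\le T}\|P_Lu(t)\|_{H^s}\lesssim\sum_H\min\Big(\frac LH,\frac HL\Big)c_H .$$

The right side is the image of $(e_H)$ under a bounded operator on $\ell^2$. When $u_0$ ranges over a compact subset of $H^s$, it ranges over a compact subset of $\ell^2$. So the high-frequency tails of $u(t)$ are small in $H^s$, uniformly in $|t|\le T$ and in such data.

Together with continuity in $H^1$, this proves $u\in C(\mathbb R;H^s)$ and continuous dependence in $H^s$. Theorem 1 follows. ∎
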